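\documentclass{scrartcl}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\nr}{\mathrm{nr}}

\title{Noether's problem for groups of nilpotency class two}
\author{Claude}
\date{Autonomous unpublished manuscript}

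\begin{document}
\maketitle

\begin{abstract}
\textbf{Abstract:} Erol and Valloni asked which relations in the Brauer group of a function field of characteristic $p$ force a form $da_1\wedge\dots\wedge da_n$ to be unramified, and how many are needed. We answer both questions for symbols when $p\geq5$, and for arbitrary systems of alternating forms when $p>n+1$. We then turn these forms into an obstruction to Noether's problem in characteristic zero. For $n,m\geq3$, with three exceptions, and $p$ large, the field of invariants of a general central extension of $(\Z/p)^n$ by $(\Z/p)^m$ is not retract rational over $\CC$. The obstruction also applies to groups with no unramified cohomology in degrees two and three.
\end{abstract}

\section{Introduction}

Let $k$ be a field, $G$ be a finite $k$-group scheme and $W$ be a generically free representation of $G$. Up to adjoining indeterminates, the field $k(G):=k(W)^G$ does not depend on $W$. Noether's problem asks whether it is rational over $k$. Weaker properties, in decreasing order of strength, are stable rationality, retract rationality and separable unirationality.

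Over $\CC$, the first counterexamples were $p$-groups of nilpotency class two, found by Saltman \cite{Saltman} by means of the unramified Brauer group. Bogomolov \cite{Bogomolov} computed this invariant for all finite groups. Jezernik and S\'anchez \cite{JS} studied it for general groups of class two and exponent $p$, and found large families where it is non-zero as well as large families where it vanishes. Little is known when it vanishes. Using unramified cohomology of degree three, Peyre \cite{Peyre} gave such a counterexample of order $p^{12}$ for every odd $p$. Hoshi, Kang and Yamasaki lowered the order to $p^9$ \cite{HKY1} and, by machine computation, to $p^5$ for $p=3,5,7$ \cite{HKY2}.

Over an algebraically closed field $k$ of characteristic $p\geq5$, Erol and Valloni \cite{EV} recently found an infinitesimal counterexample. Let $K/k$ be finitely generated and let $\beta\colon\Omega^1_K\to\Br(K)[p]$ be the differential symbol. They prove that if $n\geq3$ and $\beta(a_i\,da_j)=0$ for all $i<j$, then $da_1\wedge\dots\wedge da_n$ is unramified. This gives a central extension $G$ of $\alpha_p^3$ by $\mu_p^3$ for which $k(G)$ is not separably unirational. They leave the following open.

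\begin{question}[{\cite[Remark 4.7]{EV}}]\label{question}
For which sets of pairs $i<j$ does the vanishing of the symbols $\beta(a_i\,da_j)$ force $da_1\wedge\dots\wedge da_n$ to be unramified? What is the smallest size of such a set?
\end{question}

They also propose to study retract rationality for central extensions of $\alpha_p^n$ by $\mu_p^m$ as $n$ and $m$ vary. Our first result is a complete answer to Question \ref{question}. We write $x_+=\max(x,0)$.

\begin{thm}\label{graphthm}
Let $p\geq5$ and $\Gamma$ be a graph on $\{1,\dots,n\}$ with edge set $E$. The relations $\beta(a_i\,da_j)=0$ for $ij\in E$ force $da_1\wedge\dots\wedge da_n$ to be unramified if and only if
\begin{equation}\label{criterion}
\sum_{i=1}^nw_i<\Bigl(1-\frac1p\Bigr)\sum_{ij\in E}(w_i+w_j)_+\quad\text{for every non-zero }w\in\{-1,0,1\}^n.
\end{equation}
For $n=3$ and $n\geq5$ the least possible number of edges is $n$, and it is attained exactly by the disjoint unions of odd cycles. For $n=4$ it is $6$.
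\end{thm}

The commutator of an arbitrary central extension is a \emph{system} $B=(B_1,\dots,B_m)$ of alternating forms on a space of dimension $n$, with matrices $(b^s_{ij})$. Let $n\geq2$. We call $B$ \emph{stable} if, over an algebraic closure, there are no subspaces $0\neq I\subseteq J$ such that $\dim I+\dim J=n$ and $B_s(I,J)=0$ for all $s$.

\begin{thm}\label{stablethm}
Let $p>n+1$ and $B$ be a system of $m$ alternating forms on $k^n$.
\begin{enumerate}
\item The relations $\beta\bigl(\sum_{i<j}b^s_{ij}a_i\,da_j\bigr)=0$ for $s=1,\dots,m$ force $da_1\wedge\dots\wedge da_n$ to be unramified if and only if $B$ is stable.
\item If $G$ is a central extension of $\alpha_p^n$ by $\mu_p^m$ with stable commutator, then $k(G)$ is not separably unirational.
\item Stable systems exist if and only if
\begin{equation}\label{range}
n\geq3,\quad m\geq3,\quad (n,m)\notin\{(4,3),(4,4),(6,3)\},
\end{equation}
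and in that case they form a dense open set.
\end{enumerate}
\end{thm}

In characteristic zero $k(G)$ is always separably unirational, so it has no unramified forms of positive degree. Our main result is that the forms above nevertheless obstruct retract rationality there.

\begin{thm}\label{mainthm}
Let $G$ be a central extension of $(\Z/p)^n$ by $(\Z/p)^m$ with commutator $B$. Assume that either
\begin{enumerate}
\item $p>n+1$ and $B$ is stable, or
\item $p\geq5$ and $B=(e_i^*\wedge e_j^*)_{ij\in E}$ for a graph satisfying \eqref{criterion}.
\end{enumerate}
Then $k_0(G)$ is not retract rational over any field $k_0$ of characteristic zero. The same holds for every finite $p$-group which surjects onto $G$ and whose Frattini subgroup is central and elementary abelian.
\end{thm}

For a graph $\Gamma$, let $P_\Gamma$ be the largest group of exponent $p$ and class at most two generated by elements $g_1,\dots,g_n$ with $[g_i,g_j]=1$ for $ij\notin E$. Its order is $p^{n+|E|}$.

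\begin{corollary}\label{maincor}\leavevmode
\begin{enumerate}
\item Fix $(n,m)$ as in \eqref{range}. For a proportion $1-O(1/p)$ of the systems of $m$ alternating forms on $\F_p^n$, every central extension $G$ with that commutator has a field $\CC(G)$ which is not retract rational.
\item Let $p\geq5$ and $\Gamma$ be a graph which is not bipartite. Then $\CC(P_\Gamma)$ is not retract rational, although its unramified Brauer group is zero.
\item If $\Gamma$ is a cycle of odd length $n\geq7$, then moreover $H^3_\nr(\CC(P_\Gamma),\Q/\Z)=0$.
\end{enumerate}
\end{corollary}

Thus a commutator subgroup of order $p^3$ is enough to make the general group a counterexample, for any fixed number $n\geq7$ of generators. The triangle gives a counterexample of order $p^6$ with trivial unramified Brauer group for every $p\geq5$. We do not decide retract rationality for the remaining systems, such as pencils of forms or even cycles.

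Our estimates in characteristic $p$ start from the local lemmas of \cite{EV}, recalled in Lemma \ref{local}. The use of differential forms in characteristic $p$ to prove irrationality in characteristic zero is due to Koll\'ar \cite{Kollar}, and was extended to stable irrationality by Totaro \cite{Totaro}. Ambrosi and Valloni \cite{AV} related such forms to the reduction modulo $p$ of Noether's problem. Specialization arguments for retract rationality were developed by Colliot-Th\'el\`ene and Pirutka \cite{CTP}. As in the work of Schreieder \cite{Schreieder}, we replace resolution of singularities by the vanishing of the obstruction along the boundary. In fact we need no projective model: we follow the norms of a few logarithmic differentials along the Gauss valuations of a projective line.

\vspace{1em}
\noindent\textbf{Outline of the paper.} Section \ref{prelim} contains the local facts on differential forms and introduces \emph{tight} systems, the notion which links the two characteristics. In Section \ref{charp} we prove Theorems \ref{stablethm} and \ref{graphthm}. Section \ref{reduction} describes the reduction modulo $p$ of certain Kummer classes and symbol algebras. In Section \ref{charzero} we prove Theorem \ref{mainthm} and Corollary \ref{maincor}.

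\section{Differential forms and Brauer classes}\label{prelim}

In this section and the next, $k$ is an algebraically closed field of odd characteristic $p$ and $K$ is a finitely generated extension of $k$. Differentials are taken over $k$.

\subsection{The logarithmic valuation}

The differential symbol $\beta\colon\Omega^1_K\to\Br(K)[p]$ is the additive map sending $f\dlog g$ to the class of the cyclic algebra $[f,g)$. This algebra is split by a root of $z^p-z=f$. By a theorem of Kato \cite[Theorem 9.2.4]{GS}, if $y_1,\dots,y_N$ is a $p$-basis of $K$, the kernel of $\beta$ consists of the forms
\begin{equation}\label{kernel}
\sum_{i=1}^N(f_i^p-f_i)\dlog y_i+dh,\qquad f_i,h\in K.
\end{equation}
The algebra
\[S_{a,b}=K\langle X,Y\rangle/(YX-XY-1,\ X^p-a,\ Y^p-b)\]
is central simple of degree $p$, and its class is $-\beta(a\,db)$ \cite[Lemma 4.5]{EV}.

\begin{defi}[Unramified form]
A discrete valuation $v$ of $K$ is \emph{geometric} if its ring $R$ is the local ring of a prime divisor on a smooth $k$-variety with function field $K$. A form in $\Omega^j_K$ is \emph{regular at $v$} if it lies in $\Omega^j_R$. It is \emph{unramified} if it is regular at every geometric valuation.
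\end{defi}

A field with a non-zero unramified form of positive degree is not separably unirational \cite[Lemma 2.4]{EV}.

Fix a geometric valuation $v$, a uniformizer $y_1=t$ and lifts $y_2,\dots,y_N\in R$ of a $p$-basis of the residue field. Then $y_1,\dots,y_N$ is a $p$-basis of $K$, and the forms $\dlog y_i$ are a basis of the $R$-module $\Omega^1_R(\log):=\Omega^1_R+R\dlog t$.

\begin{defi}[Logarithmic valuation]
For $\eta\in\Omega^j_K$, we denote by $v(\eta)$ the least valuation of the coefficients of $\eta$ in a basis of $\bigwedge^j\Omega^1_R(\log)$.
\end{defi}

Thus $\eta$ is regular if and only if $v(\eta)\geq0$ and the coefficients of the terms containing $\dlog t$ have positive valuation. The next lemma is \cite[Lemmas 2.13 and 3.1]{EV}; we recall the short argument.

\begin{lemma}\label{local}\leavevmode
\begin{enumerate}
\item For every $a\in K$ there is $c\in K$ with $v(a-c^p)=v(da)$.
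\item If $\beta(\eta)=0$ and $v(\eta)\geq-M$ with $M\geq0$, then $v(d\eta)\geq-M/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $a=\sum_ec_e^py^e$ with $e\in\{0,\dots,p-1\}^N$. Terms with different $e_1$ have different valuations modulo $p$. Terms with the same $e_1$ do not cancel to leading order, by the choice of $y_2,\dots,y_N$. Hence $v(a)=\min_ev(c_e^py^e)$. The coefficient of $\dlog y_i$ in $da$ is $\sum_ee_ic_e^py^e$, so the first statement holds with $c=c_0$.

Call $a_{(0)}=c_0^p$ the constant term of $a$, so that $v(a_{(0)})\geq v(a)$. Write $\eta$ as in \eqref{kernel}. The coefficient of $\dlog y_i$ in $\eta$ has constant term $f_i^p-(f_i)_{(0)}$. If $v(f_i)<0$, this has valuation $pv(f_i)$. So $v(f_i)\geq-M/p$ in all cases, and $d\eta=-\sum df_i\wedge\dlog y_i$ gives the second statement.
\end{proof}

\subsection{Systems and their solutions}

\begin{defi}[Solution]
Let $B$ be a system of $m$ alternating forms on $k^n$. A \emph{solution} of $B$ over $K$ is a vector $a\in K^n$ such that
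\[\beta\Bigl(\sum_{i<j}b^s_{ij}a_i\,da_j\Bigr)=0\quad\text{for }s=1,\dots,m.\]
We set $\theta(a)=da_1\wedge\dots\wedge da_n$.
\end{defi}

\begin{rmk}\label{normalize}
The form $\sum_{i<j}b^s_{ij}a_i\,da_j$ differs from $\frac12B_s(a,da)$ by an exact form. So the notion of solution does not depend on the basis of $k^n$. Adding $p$-th powers to the $a_i$ also changes this form by an exact one. Given $v$, we may therefore assume by Lemma \ref{local} that $v(a_i)=v(da_i)$ for all $i$.
\end{rmk}

\begin{defi}[Tight system]
The system $B$ is \emph{tight} if for every $K$, every solution $a$ over $K$ and every geometric valuation $v$ of $K$, either $v(da_i)\geq0$ for all $i$, or $v(\theta(a))>0$.
\end{defi}

\begin{rmk}\label{tightunram}
If $B$ is tight, then $\theta(a)$ is unramified for every solution $a$. Indeed, in the first case we may take all the $a_i$ in $R$, and in the second case every coefficient of $\theta(a)$ has positive valuation.
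\end{rmk}

\begin{lemma}\label{pole}
Let $w\in\{-1,0,1\}^n$ be non-zero with $\sum w_i\geq0$. Suppose that $b^s_{ij}=0$ whenever $w_i+w_j>0$. Then $B$ has a solution $a$ such that $\theta(a)$ is not unramified.
\end{lemma}

\begin{proof}
Give $k(t,y_1,\dots,y_n)$ the $t$-adic valuation, with ring $R$, and set $a_i=t^{-w_i}y_i$. All the elements $b^s_{ij}a_ia_j$ lie in $R$. Let $K$ be the field obtained by adjoining roots of the equations $z^p-z=b^s_{ij}a_ia_j$. These equations are \'etale over $R$ and they split the classes $\beta(b^s_{ij}a_i\,da_j)=[b^s_{ij}a_ia_j,a_j)$. So $a$ is a solution over $K$. We have
\[\theta(a)=t^{-\sum w_i}\,y_1\cdots y_n\bigwedge_{i=1}^n(\dlog y_i-w_i\dlog t).\]
Since $w\neq0$, some term containing $\dlog t$ has a coefficient of valuation $-\sum w_i\leq0$. Hence $\theta(a)$ is not regular at the valuations of $K$ above $t=0$.
\end{proof}

\section{Tight systems}\label{charp}

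We now show that the systems of Theorems \ref{stablethm} and \ref{graphthm} are tight, and that the conditions given there are necessary.

\subsection{Stable systems}

\begin{prop}\label{stabletight}
If $B$ is stable and $p>n+1$, then $B$ is tight.
\end{prop}

\begin{proof}
Let $a$ be a solution with $\theta(a)\neq0$, normalized as in Remark \ref{normalize}. By the theory of elementary divisors we can write
\[\sum_{i=1}^ne_i\otimes da_i=\sum_{i=1}^nt^{-\nu_i}g_i\otimes\varepsilon_i,\qquad \nu_1\geq\dots\geq\nu_n,\]
where $g_1,\dots,g_n$ is a basis of $R^n$ and $\varepsilon_1,\dots,\varepsilon_n$ is part of a basis of $\Omega^1_R(\log)$. Then $\min_iv(da_i)=-\nu_1$ and $v(\theta(a))=-\sum\nu_i$. We assume that $\nu_1>0$ and show that $\sum\nu_i<0$.

The form $\eta_s=\sum_{i<j}b^s_{ij}a_i\,da_j$ has valuation at least $-2\nu_1$, and
\[d\eta_s=\sum_{j<l}B_s(g_j,g_l)\,t^{-\nu_j-\nu_l}\,\varepsilon_j\wedge\varepsilon_l.\]
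By Lemma \ref{local}, we have $\nu_j+\nu_l\leq2\nu_1/p$ whenever some $B_s(g_j,g_l)$ is a unit.

The flags excluded in the definition of stability form a closed subscheme of a flag variety, so $B$ remains stable over the residue field of $R$. Let $1\leq i\leq n/2$. Apply stability to the reductions of the spans of $g_1,\dots,g_i$ and of $g_1,\dots,g_{n-i}$. We find $s$, $j\leq i$ and $l\leq n-i$ such that $B_s(g_j,g_l)$ is a unit. Therefore
\[\nu_i+\nu_{n-i}\leq\frac{2\nu_1}{p},\]
and by symmetry this holds for $i=1,\dots,n-1$. Summing gives $\nu_1+\dots+\nu_{n-1}\leq(n-1)\nu_1/p$. The case $i=1$ gives $\nu_n\leq\nu_{n-1}\leq2\nu_1/p-\nu_1$. Hence
\[\sum_{i=1}^n\nu_i\leq\Bigl(\frac{n+1}{p}-1\Bigr)\nu_1<0.\qedhere\]
\end{proof}

\begin{prop}\label{existence}
Over any algebraically closed field, the stable systems of $m$ alternating forms in dimension $n\geq2$ form an open set. It is non-empty if and only if \eqref{range} holds.
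\end{prop}

\begin{proof}
Openness follows from the properness of flag varieties. Let $1\leq i\leq n/2$ and $N=2n-3i$. The flags $I\subseteq J$ of dimensions $i$ and $n-i$ form a variety of dimension $iN$. Vanishing on $I\times J$ imposes
\[\binom i2+i(n-2i)=\frac{i(N-1)}2\]
linear conditions on an alternating form. So the general system is stable if $(m-2)N>m$ for the smallest value $N=2n-3\lfloor n/2\rfloor$. This value is $3,2,4,3$ for $n=3,4,5,6$, and it is at least $4$ for $n\geq7$. This covers all the pairs in \eqref{range} except $(3,3)$. In that case a basis of the space of alternating forms is stable, since no plane is isotropic for all of them.

Conversely, a system with a common isotropic subspace of dimension $d=\lceil n/2\rceil$ is not stable. This settles $n=2$. In general these subspaces are the zeros of a section of $(\bigwedge^2\mathcal{S}^\vee)^{\oplus m}$ on the Grassmannian $\mathrm{Gr}(d,n)$, where $\mathcal{S}$ is the tautological bundle. The top Chern class of this bundle is $\sigma_\delta^m$, where $\sigma_\delta$ is the Schubert class of the partition $\delta=(d-1,\dots,1,0)$. We have $\sigma_\delta^2\neq0$, because $\delta$ is contained in its complement in the $d\times(n-d)$ rectangle. Moreover $\sigma_1^4=2$ on $\mathrm{Gr}(2,4)$ and $\sigma_{2,1}^3=2$ on $\mathrm{Gr}(3,6)$. So every section has a zero when $m\leq2$, and also in the three exceptional cases.
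\end{proof}

Let $G$ be a central extension of $\alpha_p^n$ by $\mu_p^m$. The group $\alpha_p$ is self-dual through the truncated exponential. So the $s$-th component of the commutator pairing is $(x,y)\mapsto\prod_{i,j}\exp(b^s_{ij}x_iy_j)$ for a unique alternating matrix $(b^s_{ij})$. The resulting system $B$ is what we call the commutator of $G$. Let $B^{(p)}$ be the system with entries $(b^s_{ij})^p$. Recall that $H^1(K,\alpha_p^n)=(K/K^p)^n$.

\begin{lemma}\label{lift}
If the $\alpha_p^n$-torsor defined by $a\in K^n$ lifts to a $G$-torsor, then $a$ is a solution of $B^{(p)}$.
\end{lemma}

\begin{proof}
Let $\alpha_p^2$ act on the matrix algebra $S_{0,0}$ by translating $X$ and $Y$. The resulting map $\alpha_p^2\to\mathrm{PGL}_p$ defines a central extension $H$ of $\alpha_p^2$ by $\G_m$, with commutator $\pm e_1^*\wedge e_2^*$. The twist of $S_{0,0}$ by the torsor $(a,b)$ is $S_{\pm a,\pm b}$. So the obstruction to lifting this torsor to $H$ is $\pm\beta(a\,db)$; see also \cite[Theorem 4.2]{EV}.

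Let $H_s$ be the Baer sum, over $i<j$, of the pull-backs of $H$ along $x\mapsto(b^s_{ij}x_i,x_j)$. A scalar $b$ acts on $H^1(K,\alpha_p)$ as multiplication by $b^p$. So the obstruction to lifting $a$ to $H_s$ is $\pm\beta(\sum_{i<j}(b^s_{ij})^pa_i\,da_j)$. Up to sign, $H_s$ has the same commutator as the push-out of $G$ along the $s$-th character $\mu_p^m\to\G_m$. The two then differ by a commutative extension of $\alpha_p^n$ by $\G_m$, and such an extension splits over a perfect field \cite[IV.\S3, 1.1]{DG}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stablethm}]
If $B$ is stable, then $\theta(a)$ is always unramified by Proposition \ref{stabletight} and Remark \ref{tightunram}. If it is not, choose a basis adapted to a flag $I\subseteq J$ which contradicts stability. Give weight $1$ to the basis vectors in $I$, weight $0$ to the other basis vectors in $J$, and weight $-1$ to the rest. Then Lemma \ref{pole} applies. This proves the first statement.

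For the second, let $K=k(W)^G$. The generic $G$-torsor induces an $\alpha_p^n$-torsor, given by some $a\in K^n$. Its algebra $K[T_1,\dots,T_n]/(T_i^p-a_i)$ is the field $k(W)^{\mu_p^m}$. Hence the $a_i$ are $p$-independent and $\theta(a)\neq0$. By Lemma \ref{lift}, $a$ is a solution of $B^{(p)}$, which is stable. So $\theta(a)$ is unramified and $K$ is not separably unirational.

The third statement is Proposition \ref{existence}.
\end{proof}

\subsection{Graphs}

Let $p\geq5$ and $B_\Gamma=(e_i^*\wedge e_j^*)_{ij\in E}$. For $w\in\R^n$ we set
\[\Phi(w)=\sum_iw_i-\Bigl(1-\frac1p\Bigr)\sum_{ij\in E}(w_i+w_j)_+.\]
We will use Edmonds' description of the forest polytope \cite{Edmonds}. A vector $x\in\R_{\geq0}^E$ is a convex combination of indicator vectors of forests if and only if, for every non-empty set $S$ of vertices, the sum of $x_e$ over the edges inside $S$ is at most $|S|-1$.

\begin{prop}\label{graphtight}
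If $\Gamma$ satisfies \eqref{criterion}, then $B_\Gamma$ is tight.
\end{prop}

\begin{proof}
The function $\Phi$ is linear on each chamber of the arrangement $w_i=0$, $w_i=\pm w_j$. These chambers are pointed cones spanned by vectors in $\{-1,0,1\}^n$. So \eqref{criterion} says that $\Phi<0$ on $\R^n\smallsetminus\{0\}$. Let $\deg\colon\R^E\to\R^n$ be the linear map given by $\deg(x)_i=\sum_{e\ni i}x_e$. The polytope $Z=\deg([0,1]^E)$ has support function $\sum_{ij\in E}(w_i+w_j)_+$. Hence \eqref{criterion} is equivalent to
\begin{equation}\label{interior}
d_0:=\frac p{p-1}(1,\dots,1)\text{ lies in the interior of }Z.
\end{equation}

Let $a$ be a solution with $\theta(a)\neq0$, normalized so that $v(a_i)=v(da_i)=:-\nu_i$. We assume that $\nu\neq0$ and show that $v(\theta(a))>0$. For $ij\in E$, let
\[\delta_{ij}=v(da_i\wedge da_j)+\nu_i+\nu_j\geq0.\]
Then $\delta_{ij}\geq(1-1/p)(\nu_i+\nu_j)$. This is clear if $\nu_i+\nu_j\leq0$, and otherwise it is Lemma \ref{local} applied to $a_i\,da_j$.

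Let $T\subseteq E$ be a forest, and choose a root in each component. If $i$ is the parent of $j$, complete $t^{\nu_i}da_i$ to a basis of $\Omega^1_R(\log)$. We find $c\in K$ with $v(da_j-c\,da_i)=-\nu_j+\delta_{ij}$. Making all these replacements is a unitriangular substitution, which does not change $\theta(a)$. Hence
\begin{equation}\label{forest}
v(\theta(a))\geq-\sum_i\nu_i+\Bigl(1-\frac1p\Bigr)\sum_{ij\in T}(\nu_i+\nu_j).
\end{equation}

By \eqref{interior}, for small $\epsilon>0$ we have $d_0+\epsilon\nu=\deg(x)$ with $x\in[0,1]^E$. Since $p/(p-1)\leq5/4$, we may assume that the coordinates of $\deg(x)$ are at most $4/3$. The sum of $x_e$ over the edges inside a set $S$ with $|S|\geq3$ is then at most $\frac23|S|\leq|S|-1$. For $|S|\leq2$ the same bound $|S|-1$ holds because $x_e\leq1$. So $x$ is a convex combination of forests, and one of them satisfies
\[\sum_{ij\in T}(\nu_i+\nu_j)\geq\langle d_0+\epsilon\nu,\nu\rangle>\frac p{p-1}\sum_i\nu_i.\]
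Now \eqref{forest} gives $v(\theta(a))>0$.
\end{proof}

\begin{prop}\label{graphpole}
If $\Gamma$ does not satisfy \eqref{criterion}, then $B_\Gamma$ has a solution $a$ such that $\theta(a)$ is not unramified.
\end{prop}

\begin{proof}
By assumption, the maximum of $\Phi$ on $\{-1,0,1\}^n$ is attained at some $w\neq0$, and $\Phi(w)\geq0$. Let $M$ be the set of edges $ij$ with $w_i+w_j>0$. If a vertex $i$ lay on two edges of $M$, then $w_i\geq0$, and lowering $w_i$ by $1$ would increase $\Phi$ by at least $2(1-1/p)-1>0$. So the edges of $M$ are disjoint. If $M$ is empty, we conclude by Lemma \ref{pole}.

Otherwise, give $k(t,y_1,\dots,y_n)$ the $t$-adic valuation. Set $a_l=t^{-pw_l}y_l$ unless $l$ is the larger end of an edge of $M$. For $ij\in M$ with $i<j$, set
\[z_j=t^{-w_i-w_j}y_j,\qquad a_j=(z_j^p-z_j)/a_i.\]
Then $v(a_l)=-pw_l$ for every $l$. For $ij\in M$ we have $\beta(a_i\,da_j)=[z_j^p-z_j,a_j)=0$. For the other edges $a_ia_j$ is integral. As in Lemma \ref{pole}, it follows that $a$ is a solution over a finite extension which is \'etale above $t=0$.

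For $ij\in M$ with $i<j$ we have $da_i\wedge da_j=-\dlog y_i\wedge dz_j$. So, up to a unit,
\[\theta(a)=t^{-p\Phi(w)}\bigwedge_{l=1}^n(\dlog y_l-c_l\dlog t),\]
where $c_j=w_i+w_j\in\{1,2\}$ for the larger end $j$ of an edge $ij\in M$, and $c_l=0$ for the other vertices. Some term containing $\dlog t$ therefore has a coefficient of valuation $-p\Phi(w)\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graphthm}]
The criterion follows from Propositions \ref{graphtight} and \ref{graphpole} and Remark \ref{tightunram}.

Suppose that $\Gamma$ is regular of degree $r\geq2$ and has no bipartite component. Then $\deg$ is surjective, hence open. Moreover $d_0$ is the image of the constant vector with entries $p/(r(p-1))$, which lies in $(0,1)^E$. So \eqref{interior} holds. This applies to the complete graph on four vertices, and to the disjoint unions of odd cycles, which exist for $n=3$ and all $n\geq5$.

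Conversely, suppose that \eqref{criterion} holds. Taking $w=e_i$ shows that every vertex has degree at least two. So $|E|\geq n$, and equality forces $\Gamma$ to be a disjoint union of cycles. None of them is even, since alternating weights $\pm1$ on it would give $\Phi(w)=0$. Finally, if $n=4$ and two vertices are not adjacent, giving them weight $1$ and the other two weight $-1$ yields $\Phi(w)=0$.
\end{proof}

\section{Reduction modulo \texorpdfstring{$p$}{p}}\label{reduction}

Let $p$ be odd. Fix an algebraically closed field $C$ of characteristic zero with a non-archimedean absolute value such that $|p|<1$ and $|C^\times|=\R_{>0}$. Its residue field $k$ is algebraically closed. Choose a primitive $p$-th root of unity $\zeta$ and elements $\varpi,\pi\in C$ with
\[\varpi^2=\zeta-1,\qquad\pi=\varpi^p.\]
Then $|p|=|\varpi|^{2p-2}<|\pi|<1$. The results of this section are instances of the description of Galois cohomology by differential forms due to Bloch and Kato \cite{BK}. Our valuations are not discrete, so we give direct proofs.

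\begin{defi}[Smooth valued field]
A \emph{smooth valued field} with coordinates $x_1,\dots,x_N$ is a finite extension $F$ of $C(x_1,\dots,x_N)$ with an absolute value extending the Gauss norm, whose valuation ring $\OO_F$ is a localization of an \'etale algebra over the Gauss valuation ring.
\end{defi}

The residue field of $F$ is a finite separable extension of $k(x_1,\dots,x_N)$. The derivations $D_j=x_j\,\partial/\partial x_j$ preserve $\OO_F$. For a form $\eta\in\Omega^j_{F/C}$, we denote by $|\eta|$ the largest absolute value of its coefficients in the basis given by the $\dlog x_i$. A form with $|\eta|\leq1$ has a reduction, which is a form on the residue field. Scaling by constants shows that $|\dlog f|\leq1$ for all $f\in F^\times$.

\begin{lemma}\label{kummer}Let $F$ be a smooth valued field and $u\in F^\times$ with $|\dlog u|\leq|\pi|$. Then $u=f^p(1+\pi a)$ with $f\in F^\times$ and $a\in\OO_F$, and $\pi^{-1}\dlog u$ reduces to $d\bar a$.
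\end{lemma}

\begin{proof}
The sums $\sum_ec_e^px^e$, with $e\in\{0,\dots,p-1\}^N$ and $c_e\in\OO_F/p$, form a subring of $\OO_F/p$. It contains the image of $\OO_C[x_1,\dots,x_N]$. Since $g^{-1}=g^{p-1}(g^{-1})^p$, it contains the image of the Gauss valuation ring. It is therefore the whole of $\OO_F/p$, because the relative Frobenius of an \'etale algebra is an isomorphism.

Constants are $p$-th powers, so we may assume that $|u|=1$. Write $u\equiv\sum_ec_e^px^e$ modulo $p$. The operator $\prod_j(1-D_j^{p-1})$ sends $u$ to $c_0^p$ modulo $p$. It also sends $u$ to $u$ modulo $\pi$, as $D_ju\in\pi\OO_F$. So $u\equiv c_0^p$ modulo $\pi$, and we take $f=c_0$. The last assertion follows from $\dlog u=p\dlog f+\pi\,da/(1+\pi a)$.
\end{proof}

We denote by $(u,u')$ the symbol algebra with generators $x,y$ and relations $x^p=u$, $y^p=u'$, $yx=\zeta xy$, and also its Brauer class.

\begin{lemma}\label{weyl}
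Let $F$ be a smooth valued field and $a,b\in\OO_F$. The algebra $(1+\pi a,1+\pi b)$ extends to an Azumaya algebra over $\OO_F$ with special fibre $S_{\bar a,\bar b}$.
\end{lemma}

\begin{proof}
Set $X=(x-1)/\varpi$ and $Y=(y-1)/\varpi$. Then
\[YX=\zeta XY+\varpi X+\varpi Y+1,\qquad X^p+\sum_{0<i<p}\binom pi\varpi^{i-p}X^i=a,\]
and $Y$ satisfies the same equation as $X$ with $b$ in place of $a$. The coefficients in the sum have absolute value $|\varpi|^{p-2+i}<1$. So the free $\OO_F$-module on the $X^iY^j$, for $0\leq i,j<p$, is a subalgebra. Its special fibre is a quotient of $S_{\bar a,\bar b}$ of dimension $p^2$, hence is equal to it. A finite free algebra over a local ring with central simple special fibre is Azumaya.
\end{proof}

\begin{prop}\label{reduce}
Let $B$ be a system of alternating forms on $\F_p^n$ and $F$ be a smooth valued field. Let $u_1,\dots,u_n\in F^\times$ satisfy $|\dlog u_i|\leq|\pi|$ for all $i$ and
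\begin{equation}\label{relations}
\sum_{i<j}b^s_{ij}\,(u_i,u_j)=0\ \text{ in }\Br(F)\quad\text{for all }s.
\end{equation}
Then the forms $\pi^{-1}\dlog u_i$ reduce to $d\bar a_i$ for some solution $\bar a$ of $B$ over the residue field.
\end{prop}

\begin{proof}
Write $u_i=f_i^p(1+\pi a_i)$ as in Lemma \ref{kummer}. By Lemma \ref{weyl}, the left-hand side of \eqref{relations} comes from a class in $\Br(\OO_F)$ which reduces to $-\beta(\sum_{i<j}b^s_{ij}\bar a_i\,d\bar a_j)$. It remains to see that $\Br(\OO_F)\to\Br(F)$ is injective. Let $A$ be an Azumaya algebra with $A_F=\End(M)$, and let $z\in M$ be non-zero. The $\OO_F$-module $Az$ is finitely generated and torsion-free, hence free, and it spans $M$. The map $A\to\End(Az)$ is then a homomorphism of Azumaya algebras of the same rank, hence an isomorphism.
\end{proof}

\section{Finite groups in characteristic zero}\label{charzero}

\subsection{Proof of the main Theorem}

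Recall that a variety is \emph{retract rational} if the identity map of some dense open subset factors through an open subset of an affine space. We only need the following standard consequence.

\begin{lemma}\label{connect}
Let $G$ be a finite group such that $C(G)$ is retract rational. Let $L/C$ be a field extension and $T_0,T_\infty$ be $G$-torsors over $L$. There is a $G$-torsor over an open subset of $\Pj^1_L$ containing $0$ and $\infty$ whose fibres at these points are $T_0$ and $T_\infty$.
\end{lemma}

\begin{proof}
Choose a dense open subset $U\subseteq W/G$ over which $W\to W/G$ is a torsor, and morphisms $U\to U'\to U$ with composite the identity and $U'$ open in an affine space. By Hilbert's Theorem 90, the twists of $W$ by $T_0$ and $T_\infty$ are vector spaces, so their $L$-points are dense. Hence both torsors occur as fibres over points of $U(L)$. Join the images of these points in $U'$ by a line, parametrized so that they correspond to $0$ and $\infty$, or use a constant map if they coincide. Then pull back the torsor through $U'\to U$.
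\end{proof}

\begin{prop}\label{obstruction}
Let $p$ be odd and $G$ be a central extension of $(\Z/p)^n$ by $(\Z/p)^m$, with $n\geq1$, whose commutator $B$ is tight over $k$. Let $\widetilde G$ be a finite $p$-group which surjects onto $G$ and whose Frattini subgroup is central and elementary abelian. Then $C(\widetilde G)$ is not retract rational.
\end{prop}

\begin{proof}
We identify $\Z/p$ with $\mu_p(C)$ by means of $\zeta$. The second cohomology group of an elementary abelian $p$-group with coefficients in $\F_p$ is spanned by the cup products and the Bocksteins of its characters. The Bocksteins vanish in the Galois cohomology of any field containing $C$, because such a field contains the $p^2$-th roots of unity. The cup product part of the class of a central extension is given, up to sign, by its commutator. So a $(\Z/p)^n$-torsor with Kummer classes $u_1,\dots,u_n$ lifts to $G$ if and only if \eqref{relations} holds.

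\vspace{0.5em}
\textit{\underline{First step: a torsor with infinitesimal reduction.}}

Identify the Frattini quotient of $\widetilde G$ with $(\Z/p)^N$ in such a way that the map to $(\Z/p)^n$ is given by the first $n$ coordinates. By Lemma \ref{weyl}, the algebras $(1+\pi x_i,1+\pi x_j)$ extend to Azumaya algebras over the Gauss valuation ring of $C(x_1,\dots,x_N)$. They are all split by some faithfully flat \'etale algebra. Localizing it at a prime above the maximal ideal, we get a smooth valued field $L$ with coordinates $x_1,\dots,x_N$ which splits them. Let $\ell$ be its residue field. Over $L$, the $(\Z/p)^N$-torsor with Kummer classes $1+\pi x_i$ lifts to a $\widetilde G$-torsor $T_0$.

Suppose that $C(\widetilde G)$ is retract rational, and apply Lemma \ref{connect} to $T_0$ and the trivial torsor. Over the semilocal ring of $\Pj^1_L$ at $\{0,\infty\}$, the induced $(\Z/p)^n$-torsor is given by units $u_1,\dots,u_n\in L(t)$. They satisfy \eqref{relations} in $\Br(L(t))$. After multiplying them by $p$-th powers, we may assume that
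\[u_i(0)=1+\pi x_i,\qquad u_i(\infty)=1.\]

\vspace{0.5em}
\textit{\underline{Second step: a closed set of radii.}}

For $r>0$, let $|\cdot|_r$ be the absolute value on $L(t)$ given by $|\sum c_jt^j|_r=\max|c_j|r^j$. If $c\in C$ has absolute value $r$, this makes $L(t)$ a smooth valued field with coordinates $x_1,\dots,x_N,t/c$. The corresponding basis $\dlog x_1,\dots,\dlog x_N,\dlog t$ does not depend on $r$. Set $\Theta=\dlog u_1\wedge\dots\wedge\dlog u_n$ and
\[\Sigma=\bigl\{r>0\ :\ |\dlog u_i|_r\leq|\pi|\text{ for all }i,\text{ and }|\Theta|_r=|\pi|^n\bigr\}.\]
This set is closed in $\R_{>0}$, since $r\mapsto|g|_r$ is continuous for each $g\in L(t)$.

The coefficients of $\dlog u_i-\dlog(1+\pi x_i)$ vanish at $t=0$, so the norm of this form tends to $0$ with $r$. For small $r$ the forms $\pi^{-1}\dlog u_i$ therefore reduce to $dx_i$, and $r\in\Sigma$. The coefficients of $\dlog u_i$ vanish at $t=\infty$, so $|\Theta|_r$ tends to $0$ as $r\to\infty$. Hence $\Sigma$ is neither empty nor equal to $\R_{>0}$. We reach a contradiction by showing that it is open.

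\vspace{0.5em}
\textit{\underline{Third step: openness.}}

Take a point of $\Sigma$. After rescaling $t$ we may assume that it is $r=1$, with residue field $\ell(t)$. By Proposition \ref{reduce}, the forms $\pi^{-1}\dlog u_i$ reduce to $d\bar a_i$ for a solution $\bar a$ of $B$ over $\ell(t)$. The form $\theta(\bar a)$ is the reduction of $\pi^{-n}\Theta$, so it is non-zero.

Every closed point of $\Pj^1_\ell$ defines a geometric valuation of $\ell(t)/k$. By Remark \ref{tightunram}, $\theta(\bar a)$ is thus a global section of
\[\Omega^n_{\Pj^1_\ell/k}=\bigl(\Omega^n_{\ell/k}\otimes_\ell\OO\bigr)\oplus\bigl(\Omega^{n-1}_{\ell/k}\otimes_\ell\OO(-2)\bigr),\]
and so it belongs to $\Omega^n_{\ell/k}$. In particular its logarithmic valuation is zero at $t=0$ and at $t=\infty$. Since $B$ is tight, all the $d\bar a_i$ have non-negative logarithmic valuation at these two points. That is, their coefficients in the basis $\dlog x_j,\dlog t$ have no pole at $0$ or $\infty$.

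Let $g\in L(t)$ with $|g|_1=1$. For $r$ close to $1$ we have
\[|g|_r=r^{\ord_0\bar g}\ \text{ if }r\leq1,\qquad|g|_r=r^{-\ord_\infty\bar g}\ \text{ if }r\geq1.\]
This is clear for polynomials, and follows in general by multiplicativity. A coefficient $g$ of $\pi^{-1}\dlog u_i$ either satisfies $|g|_1<1$, or has a non-zero reduction with no pole at $0$ or $\infty$. In both cases $|g|_r\leq1$ near $r=1$. So $|\dlog u_i|_r\leq|\pi|$ and $|\Theta|_r\leq|\pi|^n$ near $r=1$. Finally, some coefficient $g$ of $\pi^{-n}\Theta$ reduces to a non-zero element of $\ell$, and then $|g|_r=1$ near $r=1$. Hence $\Sigma$ contains a neighbourhood of $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The system $B$ is tight over $k$ by Proposition \ref{stabletight} or Proposition \ref{graphtight}. Let $\widetilde G$ be as in Proposition \ref{obstruction}; the group $G$ itself is allowed. If $k_0(\widetilde G)$ were retract rational, the retraction would be defined over a finitely generated subfield of $k_0$. This subfield embeds in $C$, which is algebraically closed and uncountable. So $C(\widetilde G)$ would be retract rational, contradicting Proposition \ref{obstruction}.
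\end{proof}

\subsection{General groups and groups attached to graphs}

We finish by comparing this obstruction with unramified cohomology.

\begin{lemma}\label{trees}
If $\Gamma$ is a forest, then $\CC(P_\Gamma)$ is stably rational.
\end{lemma}

\begin{proof}
Let $W_0$ be the sum of the $n$ coordinate characters of $P_\Gamma$. For each edge $e$, let $W_e$ be a faithful $p$-dimensional representation of the corresponding quotient of order $p^3$. The quotient of $W_0\oplus\bigoplus_eW_e$ by $P_\Gamma$ is generically a torsor under a split torus over $(W_0\times\prod_e\Pj(W_e))/(\Z/p)^n$. The latter is birational to the product over $\CC(u_1,\dots,u_n)$ of the Severi--Brauer varieties of the algebras $(u_i,u_j)$, for $ij\in E$.

Over a field $F\supseteq\CC$, the Severi--Brauer variety of $(u_i,u_j)$ is stably birational to the variety $N_{F(u_i^{1/p})/F}(f)=u_j$. Indeed, each becomes stably rational over the function field of the other, by Hilbert's Theorem 90. Choose a root in each component of $\Gamma$, and take $i$ to be the parent of $j$. The norm equations then express the $u_j$ successively in terms of the variables at the roots and the coordinates of the elements $f$. So their total space is rational.
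\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
The systems which are not stable form a closed subset of an affine space over $\Z$. By Proposition \ref{existence} its generic fibre lies in a hypersurface, and then so does its fibre at every large prime. The first statement follows from Theorem \ref{mainthm} by counting points.

If $\Gamma$ is not bipartite, it contains an odd cycle $\Gamma'$, and $P_\Gamma$ surjects onto $P_{\Gamma'}$. So $\CC(P_\Gamma)$ is not retract rational, by Theorems \ref{graphthm} and \ref{mainthm}. Let $S$ be the kernel of the commutator map on $\bigwedge^2\F_p^n$. By Bogomolov's formula \cite[\S5]{Bogomolov}, the unramified Brauer group is dual to the quotient of $S$ by the span of its decomposable elements. It vanishes, since $S$ is spanned by the $e_i\wedge e_j$ with $ij\notin E$.

Now let $\Gamma$ be a cycle of odd length $n\geq7$ and $P=P_\Gamma$. Let $\rho_i$ be the endomorphism of $P$ which kills $g_i$ and fixes the other generators. The $\rho_i$ are commuting idempotents. By the no-name lemma, $H^3_\nr(\CC(G),\Q/\Z)$ is a contravariant functor of the finite group $G$, compatibly with inflation from group cohomology. Each $\rho_i$ factors through the group of a path, so it acts as zero on $H^3_\nr(\CC(P),\Q/\Z)$ by Lemma \ref{trees}. Hence the idempotent $\rho=\prod_i(1-\rho_i^*)$ acts on this group as the identity. Every unramified class of degree three is inflated from $H^3(P,\Q/\Z)$ \cite[Theorem 1]{Peyre}. So it is enough to show that $\rho$ kills $H^3(P,\Q/\Z)$.

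Consider the Hochschild--Serre spectral sequence with coefficients in $\F_p$ for the central subgroup $[P,P]$. Its second page has a basis of monomials in classes of degrees one and two, each attached to a vertex or to an edge. A monomial of degree three involves at most six vertices. It is thus fixed by some $\rho_i^*$ and killed by $\rho$. Being idempotent, $\rho$ then kills $H^3(P,\F_p)$. This group surjects onto the $p$-torsion of the finite $p$-group $H^3(P,\Q/\Z)$. So the image of $\rho$ in $H^3(P,\Q/\Z)$ has no $p$-torsion and is zero.
\end{proof}

\end{document}
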